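\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\tp}{\mathsf T}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\rk}{\operatorname{rank}_+}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}

\title{Nonnegative Matrix Factorization Using Density Increments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a randomized polynomial time algorithm for least-squares nonnegative
matrix factorization that works on every input. Given a nonnegative matrix
$M$, a target rank $r$ and a constant $\eps>0$, it finds a nonnegative
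factorization of inner dimension $r^{O(\log r)}$ whose Frobenius error is
within $\eps\|M\|_F$ of the best error in inner dimension $r$. Earlier
worst-case algorithms keep the inner dimension $r$, but take time exponential
in $r$. Our guarantee extends to weighted and missing entries, and has an
analogue for Boolean matrix factorization.

The main step is to find a nonnegative rank-one matrix that is positively
correlated with a given signed matrix, assuming that one exists with a small
relative margin. We show that a basic semidefinite relaxation can either be
rounded, or tells us how to reweight the rows or the columns so that the
unknown solution becomes denser. A potential function bounds the number of
reweightings.
\end{abstract}

\section{Introduction}

Nonnegative matrix factorization (NMF) is a basic problem in data
analysis~\cite{LS99} and in polyhedral combinatorics~\cite{Yan91}. Its input
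is a matrix $M\in\R_{\ge0}^{m\times n}$. A \emph{nonnegative factorization of
inner dimension $r$} writes a matrix $A$ as a sum of $r$ matrices $uv^\tp$
with $u,v\ge0$, and the least such $r$ is the nonnegative rank $\rk(A)$. The
goal is to minimize the Frobenius error $\|M-A\|_F$ subject to $\rk(A)\le r$.

\paragraph{Exact algorithms.}
Vavasis~\cite{Vav09} proved that it is NP-hard to decide whether
$\rk(M)\le r$. Arora, Ge, Kannan, and Moitra~\cite{AGKM12} solved this
problem in polynomial time for each fixed $r$, and Moitra~\cite{Moi16}
improved the running time to $(2^rmn)^{O(r^2)}$. Time $(mn)^{o(r)}$ would
refute the Exponential Time Hypothesis~\cite{AGKM12}. Minimizing the error
exactly is NP-hard already for $r=2$~\cite{Van26}.

\paragraph{Approximation algorithms.}
If the optimal error is at most $\eps\|M\|_F$, then an algorithm
of~\cite{AGKM12} achieves error $O(\eps^{1/2}r^{1/4})\|M\|_F$ in time
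\[
  2^{\poly(r\log(1/\eps))}\poly(m,n).
\]
Faster algorithms are known under assumptions on the unknown factors, most
notably separability~\cite{DS03,AGKM12,BRRT12,GZ15}. This leaves open whether
the exponential dependence on $r$ can be avoided in the worst case by allowing
a larger inner dimension. To our knowledge, no polynomial time algorithm was
known to reach Frobenius error $0.1\|M\|_F$ with inner dimension
$2^{r^{o(1)}}$, even when $\rk(M)=r$.

We show that inner dimension $r^{O(\log r)}$ suffices, and that it continues
to suffice when the entries carry weights. For $\Omega\in[0,1]^{m\times n}$,
let $\|A\|_\Omega=\|\Omega\circ A\|_F$, where $\circ$ is the entrywise
product. A zero weight represents a missing entry. For $\kappa\ge1$, let
\[
  \OPT=\min\bigl\{\|M-A\|_\Omega:\ \rk(A)\le r,\
  \|A\|_F\le\kappa\|M\|_\Omega\bigr\}.
\]
A matrix with $\|A\|_\Omega>\|M\|_\Omega$ is improved by scaling it down. So
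the bound on $\|A\|_F$ has no effect when all weights are at least $1/\kappa$.
Ordinary NMF is the case in which $\kappa$ and all the weights equal $1$.

\begin{theorem}[Nonnegative factorization]\label{thm:nmf}
There is a randomized algorithm that, given $M,\Omega,r,\kappa$ and
$0<\eps\le1/2$, runs in time polynomial in the input size and, with
probability at least $2/3$, returns a nonnegative factorization of a matrix
$B$ such that
\[
  \|M-B\|_\Omega\le\OPT+\eps\|M\|_\Omega.
\]
Its inner dimension is at most
$\exp\bigl(O(\eps^{-4}\log^2(\kappa r/\eps))\bigr)$.
\end{theorem}

The degree of the polynomial does not depend on $r,\kappa$ or $\eps$. For
$n\times n$ matrices and constant $\eps,\kappa$, the inner dimension is
$n^{o(1)}$ whenever $r=2^{o(\sqrt{\log n})}$.

We obtain a similar result over the Boolean semiring. A $0/1$ matrix has
\emph{Boolean rank} at most $r$ if its ones form a union of $r$ rectangles
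$U\times V$. Here the known approximation schemes take time doubly exponential
in $r$~\cite{BBBKLW19,FGLPS20}, and under the Exponential Time Hypothesis so
must any exact algorithm~\cite{CIK16}.

\begin{theorem}[Boolean factorization]\label{thm:bool}
Let $M$ be a $0/1$ matrix with $N$ ones and Boolean rank at most $r$, and let
$0<\eps\le1/2$. With probability at least $2/3$, a randomized polynomial time
algorithm finds $\exp(O(\log^2(r/\eps)))$ rectangles whose union disagrees
with $M$ in at most $\eps N$ entries.
\end{theorem}

\paragraph{Positively correlated rank-one matrices.}
Both algorithms are greedy. They repeatedly add a nonnegative rank-one matrix
that is positively correlated with the current residual. The difficulty is
that the residual has entries of both signs, and maximizing the correlation is
then NP-hard~\cite{GG08}. However, as long as the error is far from optimal,
there is a solution with a \emph{relative margin}: its positive contributions
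outweigh its negative ones by a factor of $1+\Omega(\eps)$. We exploit the
margin through the following dichotomy.

\begin{center}
\begin{minipage}{0.9\linewidth}
\centering\itshape
Either a semidefinite relaxation has a solution that is almost rank one,\\
or it yields a reweighting under which the unknown solution is denser.
\end{minipage}
\end{center}
This leads to our main technical result. We write $|W|$ for the matrix of
absolute values of the entries of $W$.

\begin{theorem}[Finding positive correlation]\label{thm:corr}
There is an absolute constant $c$ with the following property. Let $t\ge1$ be
an integer, let $0<\eps\le1/2$, and put $\delta=2^{-ct^2/\eps^4}$. Let $W$ be
a real matrix with $\|W\|_F\le1$, and suppose that some nonnegative unit
vectors $u^*,v^*$ satisfy
\[
  (u^*)^\tp(W-\eps|W|)\,v^*\ge2^{-t}.
\]
Then a randomized algorithm, given $W,t,\eps$, finds with probability at least
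$1/2$ nonnegative unit vectors $u,v$ with $u^\tp Wv\ge\delta$. Its running
time is polynomial in the input size and in $1/\delta$.
\end{theorem}

We first check that the margin is available in the greedy algorithm.

\begin{proof}[Proof of Theorem~\ref{thm:nmf} given Theorem~\ref{thm:corr}]
Let $\delta$ be the value in Theorem~\ref{thm:corr} for the parameters
$t=\lceil\log_2(2\kappa r/\eps)\rceil$ and $\eps/2$, and let
$R=\lceil(\eps\delta)^{-2}\rceil$. If $R\ge m$, return $M$, written as the sum
of its rows. Otherwise $R$ and $1/\delta$ are less than $m$. We may assume
$\|M\|_\Omega=1$. Let $A$ attain $\OPT$, so that $\|A\|_\Omega\le1$. Write
$A=\sum_{i\le r}c_iu_iv_i^\tp$ with nonnegative unit vectors $u_i,v_i$. Since
the summands are nonnegative, $0\le c_i\le\|A\|_F\le\kappa$.

Start from $B=0$. We keep $\langle M-B,B\rangle_\Omega=0$, where
$\langle\cdot,\cdot\rangle_\Omega$ is the bilinear form of $\|\cdot\|_\Omega$.
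In each of at most $R$ rounds, let $e=\|M-B\|_\Omega$, stop if $e=0$, and
otherwise set
\[
  W=\Omega\circ\Omega\circ(M-B)/e.
\]
Then $\|W\|_F\le1$. Run the algorithm of Theorem~\ref{thm:corr} on $W$
independently $O(\log R)$ times, and stop if no run gives $u^\tp Wv\ge\delta$.
Otherwise add $e\delta\,uv^\tp$ to $B$, which lowers $e^2$ by at least
$\delta^2e^2$. Then multiply $B$ by
$\langle M,B\rangle_\Omega/\|B\|_\Omega^2\ge0$. This restores orthogonality
and does not increase the error.

Suppose that $e>\OPT+\eps$ in some round. By orthogonality and
Cauchy--Schwarz,
\[
  \langle W,A\rangle=\frac{\langle M-B,A-B\rangle_\Omega}{e}
  \ge e-\|M-A\|_\Omega>\eps,
  \qquad
  \langle|W|,A\rangle\le\|A\|_\Omega\le1.
\]
Thus $\langle W-\frac\eps2|W|,A\rangle\ge\eps/2$, and some $i$ has
$u_i^\tp(W-\frac\eps2|W|)v_i\ge\eps/(2\kappa r)\ge2^{-t}$. Except with
probability $1/(3R)$, the round therefore lowers $e^2$ by more than $1/R$.
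Initially $e^2=1$, so this cannot happen in all $R$ rounds.
\end{proof}

\subsection{Proof overview}

We describe the proof of Theorem~\ref{thm:corr} for constant $\eps$, beginning
with an idealized situation.

\paragraph{Hereditary solutions.}
Suppose that $W$ is a multiple of a matrix with entries in $[-1,1]$, and that
the unknown solution is a rectangle $U\times V$ containing a $2^{-t}$ fraction
of the entries. Pretend also that each of its large subrectangles is again a
solution. Let $w$ be the indicator of $U\sqcup V$, scaled to have mean one on
the rows and on the columns. We relax $ww^\tp$ to a positive semidefinite
matrix $\Sigma$ with nonnegative entries.

Call $\Sigma$ \emph{flat} if its $L_\ell$ norm is close to its mean, where
$\ell=\Theta(t)$. A flat $\Sigma$ agrees with a rank-one matrix up to a factor
of $1\pm\eps/2$, outside a $2^{-\Omega(\ell)}$ fraction of its entries. The
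margin absorbs this factor, so the rank-one matrix solves our problem. If the
relaxation has no flat solution, then duality gives a nonnegative matrix
$\Gamma$ that has a large inner product with every solution, including
$ww^\tp$. From the rows of $\Gamma$ we guess a reweighting that increases the
density of $U$ or of $V$ by a constant factor. This can happen only $O(t)$
times. Each guess costs a factor of $2^{O(t)}$, for a total of $2^{O(t^2)}$.

\paragraph{General solutions.}
For a signed matrix, a subrectangle of a solution need not be a solution. The
reweighting could favor exactly those rows of $U$ that contribute least. We
therefore let the unknown solution change from step to step. We always compare
with a rectangle that maximizes
\[
  (\text{measure})\cdot(\text{average entry})^q
\]
for a large constant $q$. Extremality forces the value of this rectangle to be
spread evenly over it. It also provides weights on the rows whose mean under
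\emph{any} reweighting gives a lower bound on the new maximum, and likewise
for the columns. These weights take the place of $w$.

Finally, a residual matrix is bounded only in Frobenius norm. We may truncate
its large positive entries, but not its large negative ones, on which our
output could concentrate. We control them by tracking their second moment
through the reweightings.

\subsection{Related work}

The proof combines a standard greedy scheme with moment arguments from
additive combinatorics.

\paragraph{Greedy low-rank approximation.}
Adding one rank-one term at a time is a familiar heuristic for
NMF~\cite{BGV08}. Without sign constraints the best term comes from a singular
value decomposition, and the greedy method has provable guarantees for convex
losses~\cite{SGS11} and for weighted approximation~\cite{BRW21}. Weak
regularity~\cite{FK99} and the cut norm algorithm of Alon and Naor~\cite{AN06}
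find rectangles whose sum is large in absolute value. They do not control the
sign of the sum.

\paragraph{Spreadness and unbalancing.}
Kelley and Meka~\cite{KM23} showed that if a random variable $\zeta$ has
nonnegative odd moments and $\|1+\zeta\|_\ell$ is close to one, then $\zeta$
is small in a high norm. They combined this with density increments, a method
carried over to matrices by Kelley, Lovett, and Meka~\cite{KLM24} and used
algorithmically in~\cite{AFKLM24}. In these works the density that increases
is that of the given object. In ours it is the density of a solution that the
algorithm never sees.

\paragraph{Entrywise powers of semidefinite solutions.}
Lovett~\cite{Lov26} applied the Schur product theorem to the normalized
covariance matrix of a pseudo-distribution. He used this to find, in a graph
with an independent set of density $2^{-t}$, a vertex set of density
$2^{-O(t^2h)}$ and edge density $2^{-h}$, by conditioning in $O(t)$ levels of
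the Lasserre hierarchy. Lemma~\ref{lem:round} uses his positivity argument.
Subsets of independent sets are independent, so the issue addressed by
Lemma~\ref{lem:extremal} does not arise in that setting.

\paragraph{Rounding relaxations.}
Barak, Kelner, and Steurer~\cite{BKS14} round sum-of-squares relaxations for
polynomials with nonnegative coefficients. Our coefficients are signed, and it
is the variables that must be nonnegative. We use only a degree-two
relaxation, and we handle its constraints by the usual round-or-cut method,
implemented with online gradient descent~\cite{Zin03}.

\subsection{Open problems}

We do not know whether the inner dimension in Theorem~\ref{thm:nmf} can be
made polynomial in $r$ for constant $\eps$. It would suffice to replace $t^2$
by $t$ in Theorem~\ref{thm:corr}. It would also be interesting to treat
nonnegative tensors of order three, for which we lack an analogue of
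Lemma~\ref{lem:round}.

\paragraph{Paper organization.}
Section~\ref{sec:corr} contains the proof of Theorem~\ref{thm:corr}, and
Section~\ref{sec:bool} derives Theorem~\ref{thm:bool} from it.
Section~\ref{sec:ai} records the use of AI.

\section{Finding positively correlated vectors}\label{sec:corr}

We begin by restating the problem in terms of probability distributions on the
rows and columns. We then study extremal rectangles, analyze the relaxation,
and combine the two into an iteration.

\paragraph{Normalization.}
Decreasing $\eps$ by a factor of at most two, assume that $1/\eps$ is an
integer. The hypothesis implies $\|W\|_F\ge2^{-t}$. So we may scale $W$ up to
have $\|W\|_F=1$, at a cost of $2^{-t}$ in the conclusion. Let $X$ and $Y$
index the nonzero rows and columns, and define
\[
  P_0(x)=\sum_yW(x,y)^2,\qquad Q_0(y)=\sum_xW(x,y)^2,\qquad
  \widetilde W(x,y)=\frac{W(x,y)}{\sqrt{P_0(x)Q_0(y)}}.
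\]
Then $P_0,Q_0$ are distributions and $\E_{P_0\times Q_0}\widetilde W^2=1$. If
$u=a\sqrt{P_0}$ and $v=b\sqrt{Q_0}$, then
\begin{equation}\label{eq:change}
  u^\tp Wv=\E_{P_0\times Q_0}[\widetilde Wab],\qquad
  \|u\|_2^2=\E_{P_0}a^2,\qquad\|v\|_2^2=\E_{Q_0}b^2.
\end{equation}
Here and below, $ab$ stands for the function $a(x)b(y)$. Put
\[
  L=2^{t+4},\qquad\tau=L^{-6},\qquad
  F=\min\{\widetilde W/L^3,1\},\qquad G=F-\eps|F|.
\]
Note that $G\le F\le1$ and $|G|\le2|F|$. We claim that some rectangle
$U\times V$ satisfies
\begin{equation}\label{eq:start}
  \E_{P_0\times Q_0}[G\one_{U\times V}]\ge\tau.
\end{equation}
The rows with $u^*(x)>L\sqrt{P_0(x)}$ have $P_0$-measure at most $L^{-2}$.
These rows of $W-\eps|W|$ thus have Frobenius norm at most $2/L$, and zeroing
$u^*$ on them loses at most $2/L$. Do the same for $v^*$. We obtain functions
$a,b$ with values in $[0,L]$ and
$\E[(\widetilde W-\eps|\widetilde W|)ab]\ge12/L$. Capping $\widetilde W$ at
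$L^3$ loses at most $L^2\,\E\widetilde W^2/L^3=1/L$. Hence
$\E[G\cdot(a/L)(b/L)]\ge\tau$, and \eqref{eq:start} follows by bilinearity.

\paragraph{Notation and parameters.}
Logarithms are in base two, and $x_+=\max\{x,0\}$. We fix
\begin{gather*}
  \xi=\eps/1000,\qquad\eta=\xi/100,\qquad h=\lceil\log(1/\eta)\rceil,\qquad
  q=80h^2,\qquad K=4h\tau^{-q},\\
  j_0=2h+4,\qquad s=\lceil(\log K)/\eta\rceil,\qquad k=2s(j_0+6),\qquad
  \ell=25k/\eps,\qquad p=\ell/(\ell-1).
\end{gather*}
Thus $k$ is even, $\ell$ is an integer, and $K\ge\max\{1/\tau,1/\eta\}$. For
constant $\eps$, each of $\log K,s,k,\ell$ is $\Theta(t)$.

A \emph{state} is a pair $(P,Q)$ of distributions on $X$ and $Y$. For a
rectangle of positive measure, let $d(U,V)$ be the mean of $G$ on $U\times V$
under $P\times Q$. The \emph{potential} and the \emph{energy} of the state are
\[
  \Phi(P,Q)=\max_{U,V}P(U)Q(V)\,d(U,V)_+^q,\qquad
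  \cE(P,Q)=1+\E_{P\times Q}F^2.
\]
We always have $\Phi\le1$. The initial state has $\cE(P_0,Q_0)\le2$, and
\eqref{eq:start} gives $\Phi(P_0,Q_0)\ge\tau^q$. The potential is used only in
the analysis.

\subsection{Extremal rectangles}

An extremal rectangle gives weights with two properties. They remain a
solution after a small part of their mass is deleted, and a reweighting that
noticeably increases their mean also increases the potential.

\begin{lemma}[Weights from an extremal rectangle]\label{lem:extremal}
Suppose $\Phi(P,Q)\ge\tau^q$. There are a power of two $d_0\in[\tau,1]$ and
functions $\rho:X\to[0,K/2]$ and $\sigma:Y\to[0,K/2]$ with
$\E_P\rho=\E_Q\sigma=1$, such that for all $S\subseteq X$ and $T\subseteq Y$,
\begin{equation}\label{eq:even}
  \E_{P\times Q}[(G-d_0)\rho\sigma\one_{S\times T}]\ge-d_0/5,
\end{equation}
and for all distributions $P'$ on $X$ and $Q'$ on $Y$,
\begin{equation}\label{eq:gain}
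  \frac{\Phi(P',Q)}{\Phi(P,Q)}\ge(1-\eta)\E_{P'}\rho,\qquad
  \frac{\Phi(P,Q')}{\Phi(P,Q)}\ge(1-\eta)\E_{Q'}\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Let $U\times V$ attain $\Phi=\Phi(P,Q)$, and write $\alpha=P(U)$,
$\beta=Q(V)$, $d=d(U,V)$. From $\alpha\beta d^q\ge\tau^q$ and $d\le1$ we get
$\alpha,\beta\ge\tau^q$ and $d\ge\tau$. Choose the power of two $d_0$ with
$d_0\le d<2d_0$. Let $\E_U,\E_V$ denote expectations under $P,Q$ conditioned
on $U,V$. Define
\[
  \phi(x)=\E_{y\in V}G(x,y),\qquad a=(q\phi/d-q+1)_+\one_U.
\]
Since $\E_U\phi=d$, we have $\E_Ua\ge1$.

Fix $P'$ and $\theta>0$, and let $\nu=P'(\phi>\theta)$. If $\nu>0$, consider
the rectangle $\{\phi>\theta\}\times V$ in the state $(P',Q)$. The AM--GM
inequality, applied after splitting $\theta$ into $q-1$ equal parts, gives
\[
  \Phi(P',Q)\ge\beta\nu\left(\theta+\frac{\E_{P'}(\phi-\theta)_+}{\nu}\right)^q
  \ge\beta q\left(\frac{q\theta}{q-1}\right)^{q-1}\E_{P'}(\phi-\theta)_+.
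\]
The resulting bound is trivial if $\nu=0$. Substituting
$\theta=d(q-1+\lambda)/q$ for $\lambda\ge0$, we obtain
\begin{equation}\label{eq:threshold}
  \Phi(P',Q)\ge\frac\Phi\alpha\left(1+\frac\lambda{q-1}\right)^{q-1}
  \E_{P'}(a-\lambda)_+.
\end{equation}
Take $P'=P$. The choice $\lambda=0$ shows that $\E_Ua=1$. The choice
$\lambda=h$ shows that $\E_U(a-h)_+\le2^{-h}\le\eta$, because $1+x\ge2^x$ on
$[0,1]$. So $\bar a=\min\{a,h\}$ has $1-\eta\le\E_U\bar a\le1$. Set
\[
  \rho=\frac{\bar a}{\alpha\,\E_U\bar a}.
\]
Then $\E_P\rho=1$ and $\rho\le2h\tau^{-q}=K/2$. The first inequality in
\eqref{eq:gain} follows from \eqref{eq:threshold} with $\lambda=0$. Define
$\bar b$ and $\sigma$ on $Y$ in the same way.

It remains to prove \eqref{eq:even}. Let $U'\subseteq U$ and $V'\subseteq V$
have conditional measures $\alpha'$ and $\beta'$. By extremality, and since
$x^{1-1/q}\le x+1/q$,
\[
  \E_{U\times V}[G\one_{U'\times V'}]\le d(\alpha'\beta')^{1-1/q}
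  \le d(\alpha'\beta'+1/q).
\]
Apply this bound to $(U\setminus U')\times V$ and to $U'\times(V\setminus V')$,
and subtract both from $\E_{U\times V}G=d$. This gives
\[
  \E_{U\times V}[G\one_{U'\times V'}]\ge d(\alpha'\beta'-2/q).
\]
Now integrate over the level sets of $\bar a\one_S$ and $\bar b\one_T$, which
take values in $[0,h]$, and divide by $\E_U\bar a\cdot\E_V\bar b\ge1/4$. We get
\[
  \E_{P\times Q}[G\rho\sigma\one_{S\times T}]
  \ge d\left(\E_{P\times Q}[\rho\sigma\one_{S\times T}]-\frac{8h^2}q\right)
  \ge d_0\,\E_{P\times Q}[\rho\sigma\one_{S\times T}]-\frac{d_0}5.\qedhere
\]
\end{proof}

\subsection{Rounding flat solutions}

In this subsection and the next, fix a state $(P,Q)$ with
$\cE(P,Q)\le2^{k/2}$ and a number $d_0\in[\tau,1]$. We discard the points of
$X$ and $Y$ that have measure zero. Give $Z=X\sqcup Y$ the distribution
$\pi=(P+Q)/2$. Unless stated otherwise, norms and inner products on $Z$ and
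$Z\times Z$ are taken with respect to $\pi$ and $\pi\times\pi$.

Let $\cK$ be the convex set of symmetric positive semidefinite matrices
$\Sigma\in[0,K^2]^{Z\times Z}$ such that
\[
  \E_{x\sim P}\Sigma(z,x)=\E_{y\sim Q}\Sigma(z,y)\quad\text{for all }z\in Z,
  \qquad\E_{P\times Q}\Sigma=1.
\]
We denote the common value in the first condition by $\mu(z)$. Thus
$\E_P\mu=\E_Q\mu=1$. If $\Sigma$ is the Gram matrix of vectors $e_z$, then
$\mu(z)$ is the inner product of $e_z$ with the unit vector
$\E_{x\sim P}e_x$. It follows that
\begin{equation}\label{eq:cov}
  \Sigma-\mu\mu^\tp\succeq0,\qquad0\le\mu\le K.
\end{equation}
Call functions $a:X\to[0,K]$ and $b:Y\to[0,K]$ a \emph{good pair} for the
state if $\E_{P\times Q}[Fab]\ge\tau/8$. The next lemma combines the
positivity argument of~\cite{Lov26} with the unbalancing argument
of~\cite{KM23}.

\begin{lemma}[Flat solutions give good pairs]\label{lem:round}
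Let $\Sigma\in\cK$, and let $S\subseteq X$ and $T\subseteq Y$ consist of the
points where $\mu\ge1-16\xi$. Suppose that
\[
  \text{\upshape(a)}\quad\|\Sigma\|_\ell\le1+\xi,\qquad\qquad
  \text{\upshape(b)}\quad
  \E_{P\times Q}[(G-d_0)\Sigma\one_{S\times T}]\ge-d_0/2.
\]
Then $(\mu\one_S,\mu\one_T)$ is a good pair.
\end{lemma}

\begin{proof}
We first show that $S\times T$ carries most of the mass. By (a) and Jensen's
inequality, $\|\mu\|_\ell\le1+\xi$. As $(x-1)_+\le x^\ell/\ell$ for $x\ge0$,
we have $\E_\pi(\mu-1-\xi)_+\le(1+\xi)/\ell\le\xi$. Therefore
\[
  \E_\pi(1-\mu)_+=\E_\pi(\mu-1)_+\le2\xi.
\]
By Markov's inequality, the complement of $Z'=S\sqcup T$ has $\pi$-measure at
most $1/8$. That is, $P(X\setminus S)+Q(Y\setminus T)\le1/4$. Since $\mu<1$
outside $Z'$, we get $\E_{P\times Q}[\Sigma\one_{S\times T}]\ge3/4$, and (b)
yields
\begin{equation}\label{eq:value}
  \E_{P\times Q}[G\Sigma\one_{S\times T}]\ge d_0/4\ge\tau/4.
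\end{equation}

Next, define the normalized covariance matrix on $Z'\times Z'$ by
\[
  C(z,z')=\frac{\Sigma(z,z')}{\mu(z)\mu(z')}-1.
\]
It is positive semidefinite by \eqref{eq:cov}. So are its entrywise powers, by
the Schur product theorem, and hence $\E[C^j\one_{Z'\times Z'}]\ge0$ for every
integer $j\ge0$. We may thus keep a single term in the binomial expansion of
$(1+C)^\ell$:
\[
  \binom\ell k\E[C^k\one_{Z'\times Z'}]
  \le\E[(1+C)^\ell\one_{Z'\times Z'}]
  \le\left(\frac{1+\xi}{(1-16\xi)^2}\right)^\ell\le\exp(40\xi\ell)=\exp(k).
\]
Since $\binom\ell k\ge(25/\eps)^k$, this gives
$\E[C^k\one_{Z'\times Z'}]\le(\eps/8)^k$. Call $(x,y)\in S\times T$
\emph{exceptional} if $|C(x,y)|>\eps/2$. As $k$ is even and $C$ is symmetric,
the exceptional pairs have $P\times Q$-measure at most $2\cdot4^{-k}$.

On the other pairs of $S\times T$ we have $G(1+C)\le G+\eps|F|=F$, so
$G\Sigma\le F\mu(x)\mu(y)$. On an exceptional pair,
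$G\Sigma-F\mu(x)\mu(y)\le2K^2|F|$. By \eqref{eq:value}, Cauchy--Schwarz and
the energy bound,
\[
  \E_{P\times Q}[F\mu(x)\mu(y)\one_{S\times T}]
  \ge\frac\tau4-2K^2\cdot2^{k/4}\cdot\sqrt2\,2^{-k}\ge\frac\tau8.
\]
The last step uses $2^{3k/4}\ge K^4\ge24K^2/\tau$.
\end{proof}

\subsection{Finding a density increment}

A \emph{witness} is a function $w:Z\to[0,K]$ with $\E_Pw=\E_Qw=1$ and
\begin{equation}\label{eq:witness}
  \E_{P\times Q}[(G-d_0)w(x)w(y)\one_{S\times T}]\ge-d_0/4
  \qquad\text{for all }S\subseteq X,\ T\subseteq Y.
\end{equation}
For a witness $w$, the matrix $ww^\tp$ belongs to $\cK$ and satisfies the
inequality in (b), with slack, for every rectangle. We search for a matrix
that also satisfies (a). If the search fails, the violations of (a) that it
encountered contain information about $w$.

\begin{lemma}[A good pair or an increment]\label{lem:test}
There is a randomized procedure that, given the state and $d_0$, runs in time
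$K^{O(\ell)}$ times a polynomial in the input size and has the following
guarantee. Either it finds a good pair, or for every witness $w$, with
probability at least $\xi/(32K^2)$ it returns a side $P^*\in\{P,Q\}$ and a
function $\gamma\ge0$ on that side such that
\[
  \E_{P^*}\gamma^p\le1,\qquad\E_{P^*}[\gamma w]\ge1+\xi/8.
\]
\end{lemma}

\begin{proof}
Put $\zeta=\tau\xi/4$, $\theta=\zeta K^{-4\ell}$ and
$I=\lceil2K^4/(\theta\zeta)\rceil=K^{O(\ell)}$. Let $\Sigma_1\in\cK$ be the
all-ones matrix. For $i=1,\ldots,I$, test the two conditions of
Lemma~\ref{lem:round} on $\Sigma_i$. If both hold, return the good pair.
Otherwise define a matrix $N_i$ on $Z\times Z$ as follows.
\begin{itemize}
\item If (a) fails, let $N_i$ be the entrywise power
$(\Sigma_i/\|\Sigma_i\|_\ell)^{\ell-1}$. It has nonnegative entries,
$\|N_i\|_p=1$, and $\langle N_i,\Sigma_i\rangle=\|\Sigma_i\|_\ell>1+\xi$.
\item If only (b) fails, let $N_i$ equal $4(d_0-G)$ on the rectangle
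$S\times T$ in (b), and zero elsewhere. Then
$\langle N_i,\Sigma_i\rangle>d_0/2$, whereas
$\langle N_i,ww^\tp\rangle\le d_0/4$ for every witness $w$.
\end{itemize}
In the first case the entries of $N_i$ are at most $K^{2\ell}$. In the second,
$\|N_i\|_2\le2+4\cdot2^{k/4}$. So $\|N_i\|_2\le K^{2\ell}$ in both cases. Let
$\Sigma_{i+1}$ be the point of $\cK$ nearest to $\Sigma_i-\theta N_i$ in $L_2$.

Suppose that no good pair is found, and let $w$ be a witness. Projection does
not increase the distance to $ww^\tp\in\cK$, so
\begin{equation}\label{eq:descent}
  \|\Sigma_{i+1}-ww^\tp\|_2^2\le\|\Sigma_i-ww^\tp\|_2^2
  -2\theta\langle N_i,\Sigma_i-ww^\tp\rangle+\theta\zeta.
\end{equation}
The initial squared distance is at most $K^4$. Summing over $i$ gives
\[
  \frac1I\sum_{i=1}^I\langle N_i,\Sigma_i-ww^\tp\rangle
  \le\frac{K^4}{2\theta I}+\frac\zeta2\le\frac{3\zeta}4.
\]
Each iteration of the second kind contributes a term of at least
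$d_0/4\ge\zeta$. Hence there are iterations of the first kind, and their terms
average to less than $\zeta$. Let $\Gamma$ be the average of $N_i$ over these
iterations. It has nonnegative entries, and
\[
  \|\Gamma\|_p\le1,\qquad
  \langle\Gamma,ww^\tp\rangle\ge1+\xi-\zeta\ge1+\xi/2.
\]

We now extract a function from $\Gamma$. Let $f(z)=\|\Gamma(z,\cdot)\|_p$, so
that $\|f\|_p\le1$, and let $\gamma_z=\Gamma(z,\cdot)/f(z)$ when $f(z)>0$.
With probability $1/2$ take $\gamma=f$. Otherwise sample $z$ with probability
proportional to $\pi(z)f(z)$ and take $\gamma=\gamma_z$. We claim that
$\langle\gamma,w\rangle\ge1+\xi/8$ with probability at least $\xi/(16K^2)$.
This is clear if $\langle f,w\rangle\ge1+\xi/8$. If not, consider
\[
  \E_{z\sim\pi}\bigl[f(z)w(z)\langle\gamma_z,w\rangle\bigr]
  =\langle\Gamma,ww^\tp\rangle\ge1+\xi/2.
\]
The points $z$ with $\langle\gamma_z,w\rangle<1+\xi/8$ contribute at most
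$(1+\xi/8)^2\le1+3\xi/8$, so the other points contribute at least $\xi/8$. The
claim follows from $w(z)\langle\gamma_z,w\rangle\le K^2$ and $\E_\pi f\le1$.

Finally, the norms of $\gamma$ in $L_p(P)$ and $L_p(Q)$ average to at most
$\|\gamma\|_p\le1$, while $\E_P[\gamma w]$ and $\E_Q[\gamma w]$ average to
$\langle\gamma,w\rangle$. Choose a side uniformly, restrict $\gamma$ to it,
and scale it to have norm one there. If $\langle\gamma,w\rangle\ge1+\xi/8$,
then at least one of the two choices gives the required function.
\end{proof}

\paragraph{Numerical precision.}
For readability we use exact real arithmetic. Apart from arithmetic
operations, roots and comparisons, the only step is the projection onto $\cK$.
This is a convex quadratic program over a bounded semidefinite set. That set
has an explicit relative interior point, namely the all-ones matrix plus half
the Euclidean projector onto the orthogonal complement of $P,Q\in\R^Z$. The
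ellipsoid method~\cite{GLS88} therefore finds a point of $\cK$ within distance
$2^{-b}$ of the projection, in time polynomial in $b$ and the input size. The
proof tolerates an additive error of $\theta\zeta/4$ in \eqref{eq:descent}, so
$b=O(\ell\log K)$ is enough. Below, $\gamma$ is needed only up to an additive
error of $\eta/K$ in each entry, so the states have polynomial bit length.

\subsection{Iterating the increment}

Reweighting directly by $\gamma$ might raise the energy, or concentrate the
distribution, by far more than it raises the potential. We truncate so that
both losses are controlled by the gain.

\begin{lemma}[One reweighting]\label{lem:step}
Suppose $\Phi(P,Q)\ge\tau^q$ and $\cE(P,Q)\le2^{k/2}$. There is a randomized
procedure, with the running time of Lemma~\ref{lem:test}, that with
probability at least $K^{-O(1)}$ returns either a good pair for $(P,Q)$, or a
state $(P',Q')$ for which $\Delta=\log(\Phi(P',Q')/\Phi(P,Q))$ satisfies
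\[
  \Delta\ge\eta,\qquad
  \cE(P',Q')\le2^{j_0+3+2\Delta}\,\cE(P,Q),\qquad
  P'\times Q'\le K\,2^{2\ell(j_0+3+2\Delta)}\,(P\times Q).
\]
The last inequality holds pointwise.
\end{lemma}

\begin{proof}
We change only one of the two distributions, and describe the change for $P$.
To \emph{reweight by} a function $g\ge0$ means to take $P'=gP/\E_Pg$.

We use the following observation twice. Let $\gamma,H,w\ge0$ be functions on
$X$ with $\E_P[\gamma H]\le1$ and $w\le K$. Put
$g_j=\gamma\one_{\{2^j<H\le2^{j+1}\}}$, so that $\E_Pg_j\le2^{-j}$. Since
$\sum_{j\ge j_0}2^{-j/2}\le\eta$, either
\begin{equation}\label{eq:tail}
  \E_P[\gamma w\one_{\{H>2^{j_0}\}}]\le\eta,
\end{equation}
or some $j\ge j_0$ has $\E_P[g_jw]\ge2^{-j/2}$. Call such a $j$ a \emph{heavy
level}. Reweighting by $g_j$ for a heavy level gives
\begin{equation}\label{eq:heavy}
  \E_{P'}w\ge2^{j/2},\qquad P'\le K2^{j/2}g_jP.
\end{equation}
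In particular, a heavy level is at most $2\log K$.

Let $d_0,\rho,\sigma$ be given by Lemma~\ref{lem:extremal}. Define the
relative energy of a row by
\[
  H_X(x)=\frac{1+\E_{y\sim Q}F(x,y)^2}{\cE(P,Q)},
\]
and define $H_Y$ symmetrically. Then $\E_PH_X=1$ and
$\cE(P',Q)=\cE(P,Q)\,\E_{P'}H_X$. Apply the observation to $(1,H_X,\rho)$, and
its analogue on $Y$ to $(1,H_Y,\sigma)$.

\medskip\noindent\emph{Case 1: one of these has a heavy level $j$.}
Say that it is on $X$, and reweight by $g_j$. By \eqref{eq:gain} and
\eqref{eq:heavy}, we have $\Delta\ge j/2-1\ge\eta$. The energy grows by a
factor of at most $2^{j+1}\le2^{2\Delta+3}$, and $P'\le K2^{j/2}P$. All three
bounds follow.

\medskip
Otherwise \eqref{eq:tail} holds on both sides. Set $\rho$ to zero where
$H_X>2^{j_0}$, set $\sigma$ to zero where $H_Y>2^{j_0}$, and rescale each to
have mean one. Call the resulting function on $X\sqcup Y$ $w$. Each scaling
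factor is at most $1/(1-\eta)$, so $w\le K$ and \eqref{eq:even} implies
\eqref{eq:witness}. Thus $w$ is a witness. Also, \eqref{eq:gain} gives
\begin{equation}\label{eq:gainw}
  \Phi(P',Q)\ge(1-\eta)^2\,\Phi(P,Q)\,\E_{P'}w,
\end{equation}
and similarly on $Y$. Run the procedure of Lemma~\ref{lem:test}. If it finds a
good pair, we are done. Suppose instead that it returns a function $\gamma$ as
in that lemma, say on $X$. Set $\gamma$ to zero where $H_X>2^{j_0}$. This does
not change $\E_P[\gamma w]$, and it ensures that the reweightings below
multiply the energy by at most $2^{j_0}$. Apply the observation to
$(\gamma,H,w)$ with $H=\gamma^{p-1}$, noting that $\gamma=H^{\ell-1}$.

\medskip\noindent\emph{Case 2: there is a heavy level $j$.}
Reweight by $g_j\le2^{(j+1)\ell}$. By \eqref{eq:heavy} and \eqref{eq:gainw},
we have $\Delta\ge j/2-1\ge\eta$ and
$P'\le K2^{2\ell(j+1)}P\le K2^{2\ell(2\Delta+3)}P$.

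\medskip\noindent\emph{Case 3: the bound \eqref{eq:tail} holds.}
Reweight by $g=\gamma\one_{\{H\le2^{j_0}\}}\le2^{j_0\ell}$. We have
$\E_P[gw]\ge1+\xi/8-\eta\ge1+10\eta$. Together with $w\le K$ and
$\E_P\gamma\le1$, this gives $1/K\le\E_Pg\le1$. Hence $P'\le K2^{j_0\ell}P$,
and \eqref{eq:gainw} shows that
$2^\Delta\ge(1-\eta)^2(1+10\eta)\ge2^\eta$.

\medskip
The procedure can compute $H_X$ and $H_Y$, and never needs $\rho$, $\sigma$ or
$w$. It guesses $d_0$, the case, the level $j$ and, in Case~1, the side. There
are $O(\log^2K)$ possibilities. The guess is correct and the call to
Lemma~\ref{lem:test} succeeds with probability at least $K^{-O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Starting from $(P_0,Q_0)$, call the procedure of Lemma~\ref{lem:step} up to
$s$ times, and stop when it returns a good pair. Abandon the run if a step is
undefined, as can happen after a wrong guess.

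Consider a run in which all calls so far have succeeded. The potential starts
at $\tau^q$ or more and never exceeds one. So the gains $\Delta$ sum to at
most $q\log(1/\tau)<\log K$, and there have been fewer than $s$ reweightings.
Consequently
\[
  \sum(j_0+3+2\Delta)\le s(j_0+5)\le k/2-1.
\]
The current energy is therefore at most $2^{k/2}$, and Lemma~\ref{lem:step}
applies to the next call as well. It follows that with probability at least
$K^{-O(s)}$ we obtain a good pair $(a,b)$ for a state $(P,Q)$ with
\[
  P\times Q\le D\,(P_0\times Q_0),\qquad D=K^s2^{\ell k}.
\]
Let $a'=aP/P_0$ and $b'=bQ/Q_0$. Then $0\le a'b'\le K^2D$. As
$\widetilde W\ge L^3F$, we also have
\[
  \E_{P_0\times Q_0}[\widetilde Wa'b']\ge L^3\,\E_{P\times Q}[Fab]\ge\tau/8.
\]
By \eqref{eq:change}, the unit vectors $u,v$ in the directions of
$a'\sqrt{P_0}$ and $b'\sqrt{Q_0}$ satisfy $u^\tp Wv\ge\tau/(8K^2D)$.

It remains to estimate the parameters. We have $h=O(\log(1/\eps))$ and
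\[
  \log K=O(th^2),\qquad s=O(th^2/\eps),\qquad k=O(th^3/\eps),\qquad
  \ell=O(th^3/\eps^2).
\]
So each of $\log D$, $s\log K$ and $\ell\log K$ is
$O(t^2h^6/\eps^3)=O(t^2/\eps^4)$. Perform $K^{O(s)}$ independent runs and
return the pair $u,v$ with the largest value of $u^\tp Wv$. For a large enough
constant $c$, the value, the success probability and the running time are as
claimed.
\end{proof}

\section{Boolean matrix factorization}\label{sec:bool}

Here a constant margin is enough, because a rectangle of an exact
factorization contains no zeros at all. This is why the dependence on $\eps$
is better than in Theorem~\ref{thm:nmf}.

\begin{proof}[Proof of Theorem~\ref{thm:bool}]
We add rectangles until at most $\eps N/2$ ones are uncovered. At a given
step, let $W_0$ equal $1$ on the uncovered ones of $M$, $0$ on the covered
ones, and $-2/\eps$ on the zeros. We add only rectangles on which $W_0$ has
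positive sum. Such a rectangle contains at most $\eps/2$ zeros per newly
covered one, so at most $\eps N/2$ zeros are covered in total. It remains to
find a rectangle with a large sum at each step.

Some rectangle $U\times V$ of the unknown factorization contains at least
$\eps N/(2r)$ uncovered ones. Try all values of $|U|$ and $|V|$. For the
correct values, restrict $W_0$ to the $m'$ rows of $M$ with at least $|V|$
ones and the $n'$ columns with at least $|U|$ ones. This submatrix contains
$U\times V$, and
\[
  \frac{\eps N}{2r}\le|U||V|\le m'n'\le\frac{N^2}{|U||V|}\le\frac{2rN}\eps.
\]
Let $W$ be the submatrix divided by $\nu=(2/\eps)\sqrt{m'n'}$. Its entries are
at most $1/\sqrt{m'n'}$ in absolute value, so $\|W\|_F\le1$. Since
$|U||V|\le N$, the normalized indicators $u^*,v^*$ of $U,V$ satisfy
\[
  (u^*)^\tp\bigl(W-\tfrac12|W|\bigr)v^*\ge\frac{\eps N}{4r\nu\sqrt N}
  \ge(\eps/r)^{O(1)}.
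\]
Theorem~\ref{thm:corr}, with margin $1/2$, gives nonnegative unit vectors with
$u^\tp Wv\ge\delta$, where $\delta=\exp(-O(\log^2(r/\eps)))$.

At most a $\delta^2/16$ fraction of the coordinates of $u$ exceed
$4/(\delta\sqrt{m'})$. The corresponding rows of $W$ have Frobenius norm at
most $\delta/4$, so zeroing these coordinates loses at most $\delta/4$. Treat
$v$ in the same way, and scale the two vectors by $\delta\sqrt{m'}/4$ and
$\delta\sqrt{n'}/4$. Their entries now lie in $[0,1]$. Replace first one
vector and then the other by the $0/1$ vector that maximizes the bilinear
form. We obtain a rectangle on which the sum of $W_0$ is at least
\[
  \nu\cdot\frac\delta2\cdot\frac{\delta^2\sqrt{m'n'}}{16}
  \ge\frac{\delta^3N}{32r}.
\]
This bound can be checked directly, and we accept any rectangle that meets it.
The process therefore ends within $R=\lceil32r/\delta^3\rceil$ steps.
Repeating each call $O(\log R)$ times gives the required success probability.
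If $R<m$, the running time is polynomial. If $R\ge m$, we instead return one
rectangle for each row of $M$.
\end{proof}

\section{AI methodology}\label{sec:ai}

The results, proofs and text of this paper were produced by an AI model,
Claude. They have not been checked by a human or by a proof assistant.

\end{document}
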